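\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wce}{wce}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{Coupled Brownian motions and quasi-Monte-Carlo designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct equal-weight integration rules as stationary states of $N$ Brownian particles driven by correlated noise. On every compact connected homogeneous manifold, and for every invariant kernel with eigenvalues $\sigma_1\geq\sigma_2\geq\cdots$, this gives $N$ nodes whose squared worst-case error is at most $12N^{-1}\sum_j\sigma_je^{-cN/j}$, with $c$ absolute. Thus quasi-Monte-Carlo designs exist for every invariant notion of finite smoothness, with constants independent of the space and of its dimension. A corresponding variance bound holds for every square integrable function. On an arbitrary closed Riemannian manifold the construction gives one unbiased point process which attains the optimal Sobolev rate $N^{-s/d}$ for all $s>d/2$, with sub-Gaussian concentration. The key ingredient is a matrix concentration inequality for coupled diffusions.
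\end{abstract}
\maketitle

\section{Introduction}

How accurate can an integration rule be when all its nodes carry the same weight? Given a probability space $(X,\mu)$ and $\bx=(x_1,\dots,x_N)\in X^N$, write
\[
\err(f)=\err(f;\bx):=\frac1N\sum_{i=1}^Nf(x_i)-\int_Xf\,d\mu .
\]
Independent nodes give errors of order $N^{-1/2}$, however regular $f$ is. Berman \cite{Be} asked how much can be gained by correlating the nodes. He proved that on the two-sphere the spherical ensemble attains the optimal rate, up to a logarithm, for functions with at most two derivatives. Here we construct point processes which attain the optimal rate for every degree of smoothness and in every dimension. On homogeneous spaces they also apply to classes of functions for which, as far as we know, no equally good equal-weight rules were known to exist, random or not.

\subsection{Background}

\subsubsection{Quasi-Monte-Carlo designs on manifolds}
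Throughout, functions are real, $X$ is a closed connected Riemannian manifold of dimension $d\geq1$, and $\mu=e^{-V}d\mathrm{vol}$ is a probability measure with $V$ smooth. The operator $L=\operatorname{div}\nabla-\nabla V\cdot\nabla$ is symmetric and nonpositive in $L^2(\mu)$. For $s>d/2$ set
\[
\wce(\bx;s):=\sup\{|\err(f;\bx)|:\ \|(-L)^{s/2}f\|_{L^2(\mu)}\leq1\}.
\]
This worst-case error is always at least $c(s)N^{-s/d}$ \cite{BC}. Configurations attaining this order are called \emph{quasi-Monte-Carlo (QMC) designs} \cite{BSSW}.

\subsubsection{Invariant kernels on homogeneous spaces}
We call $X$ \emph{homogeneous} if a compact connected Lie group $G$ acts smoothly and transitively on it, and then $\mu$ is the invariant probability measure. Let $d_0\geq1$ be the least dimension of a nonzero subspace of $T_oX$ preserved by the stabilizer of a point $o$. For the sphere $S^d$ with $G=SO(d+1)$ we have $d_0=d$.

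An \emph{invariant kernel} is a continuous positive semidefinite kernel $K$ with $K(gx,gy)=K(x,y)$. Let $\sigma_1\geq\sigma_2\geq\cdots$ be its positive eigenvalues on the functions of mean zero, with orthonormal eigenfunctions $e_j$. By Mercer's theorem, the worst-case error over the unit ball of the reproducing kernel Hilbert space of $K$ is given by
\begin{equation}\label{eq:mercer}
\wce(\bx;K)^2=\sum_j\sigma_j\err(e_j;\bx)^2 .
\end{equation}
Sobolev spaces have $\sigma_j\asymp j^{-2s/d}$. Other examples are spaces of mixed or anisotropic smoothness, and the weighted spaces used in high-dimensional integration \cite{DKS,KS}. In general the order of the $e_j$ is unrelated to their frequencies.

\subsection{Main results}

Our main result bounds the error in terms of the eigenvalues alone. Put $c_0:=2^{-12}$.

\begin{thm}\label{thm:main}
Let $K$ be an invariant kernel on a homogeneous space $X$. For every $N\geq1$ there is $\bx\in X^N$ such that
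\[
\wce(\bx;K)^2\leq\frac{12}{N}\sum_j\sigma_j\exp\Big(-\frac{c_0d_0N}{j}\Big).
\]
\end{thm}

For independent nodes the mean square error is $N^{-1}\sum_j\sigma_j$. The theorem in effect removes on the order of $d_0N$ leading eigenvalues from this sum. On $S^d$ this is a fixed proportion of the number $dN$ of free coordinates, uniformly in $d$. For $\alpha>1$ we have $\sum_jj^{-\alpha}e^{-b/j}\leq C_\alpha b^{1-\alpha}$, and so
\begin{equation}\label{eq:rate}
\sigma_j\leq j^{-\alpha}\ \text{ for all }j\quad\Longrightarrow\quad\min_{\bx}\wce(\bx;K)\leq C_\alpha N^{-\alpha/2},
\end{equation}
with a constant depending only on $\alpha$. Sobolev spaces show that this order cannot be improved.

For example, take $X=(S^d)^n$ and $K=\prod_{i\leq n}(1+w_iK_s(x_i,y_i))$, where $w_i>0$ and $K_s$ is the kernel of $(-L)^{-s}$ on functions of mean zero on $S^d$. If $1<\alpha<2s/d$, then
\[
j\sigma_j^{1/\alpha}\leq\sum_l\sigma_l^{1/\alpha}\leq\exp\Big(C\sum_iw_i^{1/\alpha}\Big).
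\]
Hence equal weights achieve the rate $N^{-\alpha/2}$ uniformly in $n$ whenever $\sum_iw_i^{1/\alpha}<\infty$. The rate obtained by Kuo and Sloan \cite{KS} on products of spheres is $N^{-1/2}$.

There is also a Monte-Carlo version, which controls each integrand separately.

\begin{thm}\label{thm:var}
Let $X$ be homogeneous. Let $U_1,U_2,\dots$ be any finite or infinite sequence of mutually orthogonal, nonzero, finite-dimensional $G$-invariant spaces of functions of mean zero, and put $m_n=\dim(U_1\oplus\dots\oplus U_n)$. For every $N$ there is a $G$-invariant probability measure on $X^N$ such that
\[
\E\,\err(f)^2\leq\frac{12}{N}\sum_n\exp\Big(-\frac{c_0d_0N}{m_n}\Big)\|f_n\|_{L^2}^2
\]
for every $f=\mathrm{const}+\sum_nf_n\in L^2(\mu)$ with $f_n\in U_n$.
\end{thm}

By invariance each node has law $\mu$, so the rule is unbiased. Under the hypothesis of \eqref{eq:rate}, taking the $U_n$ to be the eigenspaces of $K$, the root mean square error is at most $C_\alpha N^{-(\alpha+1)/2}$ for each $f$ in the unit ball. For Sobolev spaces this is the optimal order among all randomized algorithms, weighted or not (see \cite{No}).

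The next result extends the main theorem of \cite{Be} to all manifolds and all $s$, and removes the logarithm.

\begin{thm}\label{thm:sob}
For every $(X,\mu)$ and $N$ there is a probability measure $\PP_N$ on $X^N$, with all marginals equal to $\mu$, such that for every $s>d/2$
\[
\PP_N\Big(\wce(\bx;s)\leq RN^{-s/d}\Big)\geq1-e^{1-R^2/C},\qquad0<R\leq N^{d/(2d+4s)}.
\]
Here $C$ depends only on $(X,\mu)$ and $s$, and $\PP_N$ does not depend on $s$.
\end{thm}

All three theorems come from one construction. A \emph{correlation field} is a smooth field $\Gamma$ of symmetric endomorphisms of $T_{\bx}X^N=\bigoplus_iT_{x_i}X$ such that
\[
0\leq\Gamma\leq2I,\qquad\Gamma_{ii}=I\quad(1\leq i\leq N),
\]
where $\Gamma_{ii}$ are the diagonal blocks. It defines the operator
\[
\cL u:=\tr(\Gamma\nabla^2u)-\sum_i\nabla V(x_i)\cdot\nabla_iu,\qquad u\in C^\infty(X^N).
\]
On functions of a single $x_i$ this is just $L$. Thus $\cL$ describes $N$ particles, each performing the Langevin diffusion for $\mu$ (Brownian motion when $V$ is constant), which interact only through the correlation of their noise. A probability measure on $X^N$ is called \emph{stationary} if $\E\,\cL u=0$ for all smooth $u$.

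For a finite-dimensional space $E$ of smooth functions of mean zero, put
\[
\kappa(E):=\sup\{\|\nabla f\|_{L^\infty}^2:\ f\in E,\ \|\nabla f\|_{L^2(\mu)}\leq1\}.
\]

\begin{thm}\label{thm:key}
Let $E_1\supset E_2\supset\cdots$ be finite-dimensional $L$-invariant spaces of smooth functions of mean zero with
\begin{equation}\label{eq:kappa}
\kappa(E_k)\leq\kappa_k:=2^{-9}4^{-k}N .
\end{equation}
There is a correlation field whose stationary laws exist, have all marginals equal to $\mu$, and satisfy
\begin{align}
\E\,\err(f)^2&\leq\frac2N\|f\|_{L^2}^2&&(f\in L^2(\mu)),\label{eq:crude}\\
\E\sup_{f\in E_k,\ \|f\|_{L^2}\leq1}\err(f)^2&\leq\frac{\dim E_k}{N}\exp(-4^k)&&(k\geq1).\label{eq:fine}
\end{align}
\end{thm}

The eigenvalues of $L$ do not appear in these bounds. This is why the spaces $E_k$ may mix arbitrarily many frequency scales.

\subsection{Outlook on exact designs}
Kane \cite{Ka} proved that an $M$-dimensional invariant space of functions of mean zero on a homogeneous space is integrated exactly by some equal-weight rule with $O(M^2)$ nodes. He conjectured that $O(M)$ nodes suffice. Theorem \ref{thm:main}, applied to the projection kernel, proves the approximate form of his conjecture: $O(M\log(2/\varepsilon))$ nodes give $|\err(f)|\leq\varepsilon\|f\|_{L^2}$ on the whole space, for $0<\varepsilon<1$. We do not prove the exact form. Nor do we estimate the cost of simulating the diffusion, although its coefficients are given by explicit linear algebra.

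\subsection{Outline of the proof of Theorem \ref{thm:key}}
If $L\phi=-\lambda\phi$, then $\sum_i\phi(x_i)$ relaxes to zero at rate $\lambda$ under every coupling. Only the component of the noise along the vector $(\nabla\phi(x_i))_i$ keeps it away from zero. We choose $\Gamma$ to annihilate these vectors for $\phi\in E_k$. This is compatible with $\Gamma_{ii}=I$ as long as the points sample the gradients of $E_k$ well. Where they do not, we give up the badly sampled directions, with priority for the smaller spaces. Such directions are rare, because the bound $\Gamma\leq2I$ alone implies the matrix Chernoff inequality of $N/2$ independent points (Proposition \ref{prop:lieb}).

Several ideas are borrowed. Brownian motion confined to the kernel of linear constraints comes from discrepancy theory \cite{Ba,LM}, and the condition $\Gamma\leq2I$ is the analogue of the covariance bound of Bansal and Garg \cite{BG}; see also \cite{GK}. The diagonal of $\Gamma$ is restored as in the ellipsoid fitting argument of \cite{SCPW}. The use of Lieb's theorem for matrix concentration is due to Tropp \cite{Tr}, and the scalar case of Proposition \ref{prop:lieb} is a diffusion analogue of the Gaussian inequality in \cite{CDP}.

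\subsection{Further comparison with previous results}

\subsubsection{Repulsive point processes}
Determinantal processes were proposed for integration in \cite{BH}. On $S^2$ the smoothness up to which the mean square worst-case error has optimal order is $3/2$ for the harmonic ensemble, $2$ for the spherical ensemble and $3$ for the zeros of random elliptic polynomials \cite{TM}. The restriction $s\leq2$ and the logarithm in \cite{Be} cannot be avoided by choosing another negatively correlated process; see Section \ref{sec:neg}.

\subsubsection{Designs}
Exact designs of optimal order exist on spheres \cite{BRV} and on closed manifolds \cite{GG}; see \cite{XX} for recent explicit constants on $S^2$. They are QMC designs for all $s$. In particular, on a sphere the bare statement of Theorem \ref{thm:sob} also follows by rotating a design at random. These results concern the eigenfunctions below a given frequency, with constants depending on the manifold. They rest on partitions into cells smaller than the wavelength, and give nothing comparable to Theorems \ref{thm:main} and \ref{thm:var} for general kernels.

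\subsubsection{Kernel quadrature}
Error bounds in terms of the $\sigma_j$ are known when the weights may be optimized \cite{Bach,HOL}, and Krieg \cite{Kr} obtains the randomized rate $N^{-(\alpha+1)/2}$ with unequal weights. For equal weights, kernel thinning \cite{DM} applies to general kernels, but its guarantees stop at order $N^{-1}$. On tori, lattice rules come arbitrarily close to the exponent in \eqref{eq:rate} \cite{DKS}, by using finite subgroups.

\section{Preparations}

\subsection{Spectral estimates}
Let $\phi_1,\dots,\phi_m$ be an orthonormal basis of an $L$-invariant space $E$ of functions of mean zero, with $L\phi_j=-\lambda_j\phi_j$. The vector fields $\psi_j:=\lambda_j^{-1/2}\nabla\phi_j$ are orthonormal in $L^2(\mu)$, and $\kappa(E)$ is the maximum over $x$ of the largest eigenvalue of $\sum_j\psi_j(x)\otimes\psi_j(x)$.

A homogeneous space will always carry the quotient of a bi-invariant metric on $G$. Then $L$ is the Casimir operator, so finite-dimensional $G$-invariant spaces are $L$-invariant.

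\begin{lem}\label{lem:hom}
If $X$ is homogeneous and $E$ is $G$-invariant, then $\kappa(E)\leq\dim E/d_0$.
\end{lem}
\begin{proof}
The tensor $\sum_j\psi_j\otimes\psi_j$ is $G$-invariant. Its trace is therefore constant, equal to $\dim E$. Its top eigenspace at $o$ is preserved by the stabilizer, and so has dimension at least $d_0$.
\end{proof}

\begin{lem}\label{lem:weyl}
For general $(X,\mu)$, let $(\phi_j)$ be an orthonormal eigenbasis of all functions of mean zero. There is $a>0$ such that
\[
\sum_{\lambda_j^{d/2}\leq M}|\psi_j(x)|^2\leq aM\qquad(M>0,\ x\in X).
\]
In particular the span $E$ of these $\phi_j$ has $\kappa(E)\leq aM$ and $\dim E\leq aM$.
\end{lem}
\begin{proof}
If $f$ is a combination of the $\phi_j$ with $\lambda_j\leq\Lambda$, elliptic regularity and the Gagliardo--Nirenberg inequality give $\|\nabla f\|_{L^\infty}^2\leq C\Lambda^{1+d/2}\|f\|_{L^2}^2$. By duality $\sum_{\lambda_j\leq\Lambda}|\nabla\phi_j(x)|^2\leq dC\Lambda^{1+d/2}$. Now sum over dyadic ranges of $\lambda_j$.
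\end{proof}

\subsection{Stationary laws}
Fix a correlation field $\Gamma$. At a minimum point of $u$ we have $\cL u\geq0$. Hence the subspace $\cL C^\infty(X^N)$ of $C(X^N)$ misses the open convex cone of strictly negative functions. By the Hahn--Banach theorem some probability measure annihilates it, so stationary laws exist. Under any of them $\E\,Lf(x_i)=0$ for all smooth $f$, and therefore each $x_i$ has law $\mu$.

\subsection{A matrix concentration inequality}
We use Lieb's theorem \cite[Theorem 6]{Li}: for a fixed symmetric matrix $H_0$, the function $B\mapsto\tr\exp(H_0+\log B)$ is concave on positive definite matrices.

\begin{prop}\label{prop:lieb}
Let $A$ be a smooth function on $X$ with values in symmetric matrices. Under any stationary law of any correlation field,
\[
\E\,\tr\exp\Big(\sum_{i=1}^NA(x_i)\Big)\leq\tr\Big[\Big(\int_Xe^{2A}d\mu\Big)^{N/2}\Big].
\]
\end{prop}
\begin{proof}
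Let $B_t=e^{tL}(e^{2A})$, with the semigroup applied entrywise. These matrices are positive definite. Put
\[
\Phi(H)=\tr e^H,\qquad H_t(\bx)=\frac12\sum_i\log B_t(x_i),\qquad u_t=\Phi(H_t).
\]
We claim that $\cL u_t\leq\partial_tu_t$. Fix $t$ and $\bx$, and let $v,w$ run over the union of orthonormal bases of the spaces $T_{x_i}X$. For $v\in T_{x_i}X$, let $\ell_v'$ and $\ell_v''$ be the first and second derivatives at $\varepsilon=0$ of
\[
\ell_v(\varepsilon):=\log\big(B_t(x_i)+\varepsilon\,\partial_vB_t(x_i)\big).
\]
Since $(L-\partial_t)B_t=0$ and $\Gamma_{ii}=I$, the chain rule gives $(\cL-\partial_t)H_t=\frac12\sum_v\ell_v''$. Also $\partial_vH_t=\frac12\ell_v'$. Hence
\[
(\cL-\partial_t)u_t=\frac12\sum_v\Phi'(H_t)[\ell_v'']+\frac14\sum_{v,w}\Gamma_{vw}\Phi''(H_t)[\ell_v',\ell_w'].
\]
The function $\Phi$ is convex, so the matrix $\big(\Phi''(H_t)[\ell_v',\ell_w']\big)_{v,w}$ is positive semidefinite. As $\Gamma\leq2I$,
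\[
(\cL-\partial_t)u_t\leq\frac12\sum_v\Big(\Phi'(H_t)[\ell_v'']+\Phi''(H_t)[\ell_v',\ell_v']\Big).
\]
Each summand is the second derivative at $0$ of $\tr\exp\big(H_t-\ell_v(0)+\ell_v(\varepsilon)\big)$, which is nonpositive by Lieb's theorem. This proves the claim.

It follows that $\frac{d}{dt}\E u_t\geq\E\,\cL u_t=0$. Finally, $\E u_0$ is the left side of the asserted inequality. Since $X$ is connected, $B_t\to\int e^{2A}d\mu$ uniformly as $t\to\infty$, so $\E u_t$ tends to the right side.
\end{proof}

Apply this to the scalar function $A=\varepsilon f$, with $f$ smooth and of mean zero, and compare the terms of order $\varepsilon^2$. We get $\E\big(\sum_if(x_i)\big)^2\leq2N\|f\|_{L^2}^2$. By density, \eqref{eq:crude} holds for every correlation field.

\section{Proofs of the main results}

Fix spaces $E_k$ as in Theorem \ref{thm:key}. A nonzero space has $\kappa\geq1$, so $E_k=0$ for large $k$. Give $E_k$ the Euclidean norm $\|\nabla f\|_{L^2(\mu)}$ and define
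\[
J_k=J_k(\bx):E_k\to T_{\bx}X^N,\qquad J_kf=(\nabla f(x_1),\dots,\nabla f(x_N)).
\]
Then $F_k:=J_k^*J_k=\sum_iA_k(x_i)$, where $A_k(x)$ is the operator of the quadratic form $|\nabla f(x)|^2$ on $E_k$. We have
\begin{equation}\label{eq:A}
0\leq A_k\leq\kappa_kI,\qquad\operatorname{rank}A_k\leq d,\qquad\int_XA_k\,d\mu=I .
\end{equation}
The deviation of $F_k$ from its mean $NI$ is measured by the \emph{defect}
\[
Y_k:=\#\{\text{eigenvalues of }F_k\text{ in }[0,N/4]\}+\tr(F_k/N-2)_+ ,
\]
where eigenvalues are counted with multiplicity. Below, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert--Schmidt norm.

\subsection*{Step 1: The defect is small}

\begin{lem}\label{lem:defect}
Under any stationary law of any correlation field,
\[
\E Y_k\leq2\dim E_k\cdot e^{-64\cdot4^k},\qquad\log\E\,e^{Y_k/(4d)}\leq\dim E_k\cdot e^{-64\cdot4^k/d}.
\]
\end{lem}
\begin{proof}
Suppose that a smooth matrix function satisfies $0\leq A\leq\tau I$ and $\int A\,d\mu=rI$, and put $F=\sum_iA(x_i)$. By convexity, $e^{\pm A/\tau}\leq I+(e^{\pm1}-1)A/\tau$. Proposition \ref{prop:lieb}, applied to $\pm A/(2\tau)$, gives
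\[
\E\tr e^{\pm F/(2\tau)}\leq\tr I\cdot\exp\big((e^{\pm1}-1)rN/(2\tau)\big).
\]
Since $(e-1)/2-1<-1/8$ and $(e^{-1}-1)/2+1/8<-1/8$, both
\begin{equation}\label{eq:chernoff}
\E\tr e^{(F-2rN)/(2\tau)}\quad\text{and}\quad\E\tr e^{(rN/4-F)/(2\tau)}\quad\text{are at most}\quad\tr I\cdot e^{-rN/(8\tau)}.
\end{equation}
Put $m=\dim E_k$, $T_+=e^{(F_k-2N)/(2\tau)}$ and $T_-=e^{(N/4-F_k)/(2\tau)}$.

First take $\tau=\kappa_k$. Then $N/(2\tau)\geq1$, so $Y_k\leq\tr T_++\tr T_-$. Since $N/(8\kappa_k)=64\cdot4^k$, the first assertion follows from \eqref{eq:chernoff} with $A=A_k$ and $r=1$.

Next take $\tau=d\kappa_k$. Let $A$ be the derivation induced by $A_k$ on the exterior power $\bigwedge^rE_k$. Its eigenvalues are sums of $r$ eigenvalues of $A_k$ with distinct indices. Hence \eqref{eq:A} gives $0\leq A\leq\tau I$ and $\int A\,d\mu=rI$. Now \eqref{eq:chernoff} says that $\E\tr\bigwedge^rT_\pm\leq\binom mre^{-rN/(8\tau)}$. Summing over $r$,
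\[
\E\det(I+T_\pm)\leq\exp\big(me^{-N/(8\tau)}\big).
\]
As $N/(2\tau)\geq1/d$ and $\log2\geq1/2$, we have $e^{Y_k/(2d)}\leq\det(I+T_+)\det(I+T_-)$. The Cauchy--Schwarz inequality gives the second assertion.
\end{proof}

\subsection*{Step 2: Construction of the correlation field}

\begin{prop}\label{prop:field}
There is a correlation field $\Gamma$ such that, at every $\bx\in X^N$ and for every $k\geq1$,
\begin{equation}\label{eq:noise}
\tr(J_k^*\Gamma J_k)\leq24NZ_k,\qquad Z_k:=\sum_{l\geq k}2^{l-k}Y_l .
\end{equation}
\end{prop}
\begin{proof}
Fix a smooth function $\chi:\mathbb{R}\to[0,1]$ equal to $0$ on $(-\infty,1/8]$ and to $1$ on $[1/4,\infty)$. Set
\[
Q_k=\chi(J_kJ_k^*/N),\qquad\Theta_0=I,\qquad\Theta_k=(I-Q_k)\Theta_{k-1}.
\]
These are contractions of $T_{\bx}X^N$ depending smoothly on $\bx$. For large $k$ we have $Q_k=0$, and we write $\Theta$ for the final value of $\Theta_k$. Note that
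\begin{equation}\label{eq:Q}
Q_k^2\leq\frac8NJ_kJ_k^*,\qquad\Theta_k-\Theta=\sum_{l>k}Q_l\Theta_{l-1}.
\end{equation}

\emph{Restoring the diagonal.} Let $\pi_i$ be the projection to $T_{x_i}X$. By \eqref{eq:Q} and \eqref{eq:kappa}, $\|\pi_iQ_k\|^2\leq8\kappa_k/N=4^{-k}/64$. Therefore
\[
\|\pi_i(I-\Theta)\|\leq\sum_{k\geq1}\|\pi_iQ_k\|\leq\frac18 .
\]
Consider the linear map $\mathcal{T}$ on block diagonal symmetric operators which sends $D$ to the block diagonal part of $\Theta D\Theta^*$. Writing $\Theta=I-(I-\Theta)$ and estimating each block,
\[
\|\mathcal{T}D-D\|\leq\Big(\frac28+\frac1{64}\Big)\|D\|\leq\frac13\|D\|.
\]
By the Neumann series, $D:=\mathcal{T}^{-1}I$ exists, is smooth in $\bx$, and satisfies $\|D-I\|\leq1/2$. Define
\[
\Gamma:=\Theta D\Theta^* .
\]
Its diagonal blocks are the identity, and $0\leq\Gamma\leq\frac32\Theta\Theta^*\leq2I$. So $\Gamma$ is a correlation field.

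\emph{Estimating the remaining noise.} The nonzero eigenvalues of $J_kJ_k^*$ are those of $F_k$. By the choice of $\chi$,
\begin{equation}\label{eq:own}
\|J_k^*\Theta_k\|_2^2\leq\|J_k^*(I-Q_k)\|_2^2\leq\frac N4Y_k .
\end{equation}
It remains to account for the later factors, that is, for $B:=\Theta_k-\Theta$. Let $l>k$. The inclusion $E_l\subset E_{l-1}$ gives $J_lJ_l^*\leq J_{l-1}J_{l-1}^*$. Hence, by \eqref{eq:Q} and \eqref{eq:own},
\[
\|Q_l\Theta_{l-1}\|_2^2\leq\frac8N\|J_{l-1}^*\Theta_{l-1}\|_2^2\leq2Y_{l-1}.
\]
By the Cauchy--Schwarz inequality,
\[
\|B\|_2^2\leq\Big(\sum_{l\geq k}\sqrt{2Y_l}\Big)^2\leq4Z_k .
\]
We also have $\|B\|\leq2$ and $J_kJ_k^*\leq2N+(J_kJ_k^*-2N)_+$. Consequently
\[
\|J_k^*B\|_2^2\leq2N\|B\|_2^2+4NY_k\leq12NZ_k .
\]
Together with \eqref{eq:own} this gives $\|J_k^*\Theta\|_2^2\leq(\frac12+\sqrt{12})^2NZ_k\leq16NZ_k$. Since $\Gamma\leq\frac32\Theta\Theta^*$, we obtain \eqref{eq:noise}.
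\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
Take $\Gamma$ from Proposition \ref{prop:field}, and any stationary law. Only \eqref{eq:fine} remains to be proved. For a normalized eigenfunction $\phi_j$ of mean zero, put
\[
S_j=\sum_i\phi_j(x_i),\qquad\Psi_j=(\psi_j(x_1),\dots,\psi_j(x_N)),\qquad\gamma_j=\langle\Gamma\Psi_j,\Psi_j\rangle .
\]
Then $\cL S_j=-\lambda_jS_j$ and $\nabla S_j=\lambda_j^{1/2}\Psi_j$, so
\begin{equation}\label{eq:ito}
\cL S_j^2=2\lambda_j(\gamma_j-S_j^2).
\end{equation}
On taking expectations the eigenvalue cancels: $\E S_j^2=\E\gamma_j$.

Let $\phi_j$ run over an $L^2$-orthonormal eigenbasis of $E_k$. The functions $\lambda_j^{-1/2}\phi_j$ are orthonormal for the norm used to define $J_k^*$, so $\sum_j\gamma_j=\tr(J_k^*\Gamma J_k)$. Proposition \ref{prop:field} and Lemma \ref{lem:defect} give
\[
\E\sum_jS_j^2\leq48N\dim E_k\sum_{l\geq k}2^{l-k}e^{-64\cdot4^l}\leq N\dim E_k\cdot e^{-4^k}.
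\]
Dividing by $N^2$ yields \eqref{eq:fine}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
If the list of eigenvalues is finite, append a zero. Call $n$ a \emph{break} if $\sigma_n>\sigma_{n+1}$. For a break $n$, the span of $e_1,\dots,e_n$ is a sum of eigenspaces of $K$, and so is $G$-invariant. Let $E_k$ be this span for the largest break $n\leq d_0\kappa_k$, and let $E_k=0$ if there is none. By Lemma \ref{lem:hom}, Theorem \ref{thm:key} applies. Put $b_j=N\,\E\,\err(e_j)^2$. We claim that for every break $n$,
\begin{equation}\label{eq:partial}
\sum_{j\leq n}b_j\leq6n\exp\Big(-\frac{d_0N}{2^{11}n}\Big).
\end{equation}
If $n>d_0\kappa_1=2^{-11}d_0N$, this follows from the bound $b_j\leq2$ of \eqref{eq:crude}, since $2e<6$. Otherwise choose $k\geq1$ with $d_0\kappa_{k+1}<n\leq d_0\kappa_k$. Then $e_1,\dots,e_n\in E_k$, $\dim E_k\leq4n$ and $4^k>d_0N/(2^{11}n)$. So \eqref{eq:partial} follows from \eqref{eq:fine}.

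At least $n/2$ integers lie in $[n/2,n]$. The right side of \eqref{eq:partial} is therefore at most $12\sum_{j\leq n}e^{-c_0d_0N/j}$. Multiply by $\sigma_n-\sigma_{n+1}$ and sum over the breaks. By \eqref{eq:mercer},
\[
N\,\E\wce(\bx;K)^2=\sum_j\sigma_jb_j\leq12\sum_j\sigma_je^{-c_0d_0N/j}.
\]
Some configuration does at least as well as the mean.\qed

\subsection{Proof of Theorem \ref{thm:var}}
The function $h(j)=12N^{-1}e^{-c_0d_0N/j}$ is increasing. First fix $r$ and put $U=U_1\oplus\dots\oplus U_r$, with the $L^2$ norm. Let $B$ be the operator on $U$ equal to $h(m_n)$ on $U_n$. Each $G$-invariant law on $X^N$ defines a symmetric operator $C$ on $U$ by $\langle Cf,f\rangle=\E\,\err(f)^2$. These operators form a compact convex set $\mathcal{C}$. We must show that some $C\in\mathcal{C}$ satisfies $C\leq B$.

If not, separate $\mathcal{C}$ from the closed convex set $\{T:T\leq B\}$. This gives $W\geq0$ with
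\[
\tr(WC)>\tr(WB)\qquad\text{for all }C\in\mathcal{C}.
\]
Since $B$ and all $C\in\mathcal{C}$ commute with $G$, we may average $W$ over $G$. It is then the operator of an invariant kernel $K$, with eigenvalues $\sigma_1\geq\sigma_2\geq\cdots$. Take $\bx$ from Theorem \ref{thm:main}, and let $C$ correspond to the law of $g\bx$, with $g$ Haar distributed. Then
\[
\tr(WC)=\wce(\bx;K)^2\leq\sum_j\sigma_jh(j)\leq\tr(WB).
\]
The last step is the rearrangement inequality for traces, as the $j$th smallest eigenvalue of $B$ is at least $h(j)$. This is a contradiction.

For an infinite sequence, take a weak limit point of the resulting laws as $r\to\infty$. It is invariant and satisfies the inequality for all finite sums $\sum f_n$. Its marginals are $\mu$, so both sides are continuous in $L^2(\mu)$, and the general case follows.\qed

\subsection{Proof of Theorem \ref{thm:sob}}
Use the notation of Lemma \ref{lem:weyl}, and put $M_k=2^{-9}4^{-k}N/a$ for $k\in\mathbb{Z}$. For $k\geq1$ let $E_k$ be spanned by the $\phi_j$ with $\lambda_j^{d/2}\leq M_k$. Then \eqref{eq:kappa} holds and $\dim E_k\leq N$. Let $\PP_N$ be a stationary law for the field of Proposition \ref{prop:field}. Set $\alpha=2s/d>1$ and
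\[
I_k=\{j:M_{k+1}<\lambda_j^{d/2}\leq M_k\},\qquad W_k=\sum_{j\in I_k}S_j^2,\qquad g_k=\sum_{j\in I_k}\gamma_j .
\]
From now on $C$ depends only on $(X,\mu)$ and $s$. We have
\begin{equation}\label{eq:shells}
\wce(\bx;s)^2=N^{-2}\sum_j\lambda_j^{-s}S_j^2\leq CN^{-2-\alpha}\sum_{k\in\mathbb{Z}}4^{\alpha k}W_k .
\end{equation}

The eigenvalues with index in $I_k$ lie in $[\Lambda,16\Lambda]$, where $\Lambda=M_{k+1}^{2/d}$. By \eqref{eq:ito} and the Cauchy--Schwarz inequality,
\[
\cL W_k\leq-2\Lambda W_k+32\Lambda g_k,\qquad\langle\Gamma\nabla W_k,\nabla W_k\rangle\leq64\Lambda W_kg_k .
\]
For an integer $p\geq1$, the identity $\E\,\cL W_k^p=0$ now gives $\E W_k^p\leq16(2p-1)\E(W_k^{p-1}g_k)$. By H\"older's inequality,
\begin{equation}\label{eq:moment}
\|W_k\|_{L^p}\leq32p\,\|g_k\|_{L^p}.
\end{equation}
For $k\leq0$ we use $\Gamma\leq2I$ and Lemma \ref{lem:weyl}, which give $g_k\leq2NaM_k\leq4^{-k}N^2$. For $k\geq1$ we use $g_k\leq24NZ_k$, from \eqref{eq:noise}. Insert these bounds and \eqref{eq:moment} in \eqref{eq:shells}, and sum the geometric series:
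\begin{equation}\label{eq:almost}
\big\|\wce(\,\cdot\,;s)^2\big\|_{L^p}\leq CpN^{-\alpha}\Big(1+\frac1N\sum_{l\geq1}4^{\alpha l}\|Y_l\|_{L^p}\Big).
\end{equation}

By Lemma \ref{lem:defect}, the variable $\xi=Y_l/(4d)$ satisfies $\E e^\xi\leq e^{\nu_l}$, where $\nu_l=Ne^{-4^l/d}$. Hence $\E(\xi-\nu_l)_+^p\leq p!$ and $\E\xi^p\leq p!\,(e^{\nu_l}-1)$. It follows that
\[
\|\xi\|_{L^p}\leq\nu_l+p,\qquad\text{and}\qquad\|\xi\|_{L^p}\leq2p\,\nu_l^{1/p}\quad\text{if }\nu_l\leq1 .
\]
Use the first bound when $4^l\leq2d\log N$. For the other $l$ we have $\nu_l\leq e^{-4^l/(2d)}$, and we use the second. This gives
\[
\sum_{l\geq1}4^{\alpha l}\|Y_l\|_{L^p}\leq C\big(N+p(\log N)^\alpha+p^{1+\alpha}\big).
\]
So for $p\leq N^{1/(1+\alpha)}$ the right side of \eqref{eq:almost} is at most $C_1pN^{-\alpha}$, with $C_1\geq1$.

The hypothesis on $R$ says that $R^2\leq N^{1/(1+\alpha)}$. Take $p=\lfloor R^2/(eC_1)\rfloor$. If $p\geq1$, Markov's inequality gives
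\[
\PP_N\big(\wce(\bx;s)>RN^{-s/d}\big)\leq(C_1p/R^2)^p\leq e^{-p}\leq e^{1-R^2/(eC_1)}.
\]
If $p=0$, the last expression exceeds $1$.\qed

\subsection{Negative correlation is not enough}\label{sec:neg}
We end with an elementary bound which explains why we had to leave the determinantal setting. Consider an $N$-point process on $S^2$ with uniform intensity whose two-point correlation function, relative to $\mu\otimes\mu$, satisfies $\rho_2\leq N^2$. Every $N$-point determinantal process with Hermitian kernel and uniform intensity is of this type.

\begin{prop}
For such a process $\E\wce(\bx;s)^2\geq c(s)N^{-2}$ for all $s>1$, and $\E\wce(\bx;2)^2\geq cN^{-2}\log N$.
\end{prop}
\begin{proof}
The function $q=N^2-\rho_2$ satisfies $0\leq q\leq N^2$ and $\int q(x,y)\,d\mu(y)=N$. Thus $\operatorname{Var}\sum_if(x_i)=\frac12\iint(f(x)-f(y))^2q\,d\mu\,d\mu$. By the addition formula,
\[
\E\wce(\bx;s)^2=\frac1{N^2}\iint\sum_{l\geq1}\frac{(2l+1)(1-P_l(\cos r))}{(l^2+l)^s}\,q(x,y)\,d\mu(x)\,d\mu(y),
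\]
where $r$ is the distance from $x$ to $y$ and $P_l$ is the Legendre polynomial. A cap of radius $r$ has measure at most $r^2/4$. So at least half of the mass $N$ of $q$ lies in the region $r^2\geq2/N$. There the term $l=1$ is at least $c(s)/N$. When $s=2$, the bound $1-P_l(\cos r)\geq cl^2r^2$ for $lr\leq1$ shows that the whole sum is at least $cN^{-1}\log N$ in this region.
\end{proof}

\end{document}
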